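\documentclass[11pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=black]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
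\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\Mx}{\mathsf M}
\newcommand{\bp}{\mathbf p}
\newcommand{\bq}{\mathbf q}
\newcommand{\tS}{\widetilde S}
\newcommand{\dd}{\mathsf d}
\newcommand{\ii}{\mathrm i}
\newcommand{\ep}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\Sing}{\mathrm{Sing}}
\newcommand{\Reg}{\mathrm{Reg}}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\li}{li}

\begin{document}

\title[Exponential mixing without focal points]{Exponential Mixing of Equilibrium States for Geodesic Flows over Rank 1 Manifolds without Focal Points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed rank 1 manifold without focal points, of any dimension. We prove that the equilibrium state of a H\"older potential, or of a multiple of the geometric potential, is exponentially mixing for the geodesic flow as soon as the singular set does not carry full pressure. This always applies to the measure of maximal entropy, and on surfaces it applies to $q\vp^u$ for all $q<1$. We also count closed geodesics with a power saving error term and show that the pressure is real analytic wherever the pressure gap holds.
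\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns the speed at which equilibrium states of non-uniformly hyperbolic geodesic flows mix. Uniqueness of these measures is well understood. In nonpositive curvature and rank 1 it was proved by Knieper \cite{Kn} for the measure of maximal entropy, and by Burns, Climenhaga, Fisher and Thompson \cite{BCFT} for potentials with a pressure gap. Chen, Kao and Park \cite{CKP1} proved it under the same condition for surfaces without focal points, together with the Bernoulli property, equidistribution of closed geodesics, and $C^1$ regularity of the pressure function. We show that the pressure gap alone forces exponential mixing, in every dimension.

We first fix the terminology. Throughout, $M$ is a closed connected $C^\infty$ Riemannian manifold without focal points, $\dim M\ge2$, and $(f_t)$ is the geodesic flow on $T^1M$. A vector is \emph{singular} if its geodesic carries a nonzero parallel orthogonal Jacobi field, and \emph{regular} otherwise. The singular vectors form a compact invariant set $\Sing$ with complement $\Reg$. We always assume that $M$ has \emph{rank 1}, that is, $\Reg\neq\emptyset$; this holds for surfaces of genus at least 2. The \emph{pressure} of a continuous function $\vp$ is
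\[
P(\vp)=\sup_\mu P_\mu(\vp),\qquad P_\mu(\vp)=h_\mu(f_1)+\int\vp\,d\mu,
\]
where $\mu$ ranges over invariant probability measures. A maximizer is an \emph{equilibrium state}. The supremum over measures carried by $\Sing$ is $P(\Sing,\vp)$, and $\vp$ has the \emph{pressure gap} if $P(\Sing,\vp)<P(\vp)$. Let $\cH$ be the real vector space spanned by the H\"older functions and the \emph{geometric potential}
\[
\vp^u(v)=-\frac{d}{dt}\Big|_{t=0}\log\det\big(df_t|_{E^u(v)}\big).
\]

\begin{thmx}\label{A}
Let $M$ be a closed rank 1 manifold without focal points, and let $\vp\in\cH$ have the pressure gap. Then $\vp$ has a unique equilibrium state $\mu$. It is fully supported and exponentially mixing: for each $\alpha\in(0,1]$ there are $C,c>0$ such that
\[
\Big|\int\psi_1\cdot\psi_2\circ f_t\,d\mu-\int\psi_1\,d\mu\int\psi_2\,d\mu\Big|\le Ce^{-ct}\|\psi_1\|_{C^\alpha}\|\psi_2\|_{C^\alpha}
\]
for all $t\ge0$ and all $\alpha$-H\"older functions $\psi_1,\psi_2$ on $T^1M$.
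\end{thmx}

The hypothesis is necessary for this conclusion, since without the gap $\Sing$ carries an equilibrium state. The zero potential always has the gap \cite{Kn,LWW,CKP2}. In particular, Knieper's measure on every closed rank 1 manifold of nonpositive curvature is exponentially mixing.

The main new assertion in Theorem~\ref{A} is the rate. In higher dimensions, uniqueness and the Kolmogorov property for H\"older potentials were obtained in \cite{CKP2}; see also Call--Thompson \cite{CT} and Wu \cite{Wu} for the Kolmogorov and Bernoulli properties, and \cite{CKW,LP,LOP} for other uniqueness theorems. Exponential mixing for Anosov flows goes back to Dolgopyat \cite{Do} and Liverani \cite{Li}. Tsujii and Zhang \cite{TZ} settled the three-dimensional case. For contact Anosov flows in higher dimensions, \cite{GLP} treats the measure of maximal entropy under a bunching condition, and Stoyanov \cite{St} treats Gibbs measures that have a Pesin set with exponentially small tails. We need neither condition, nor uniform hyperbolicity. For non-uniformly hyperbolic diffeomorphisms, exponential mixing follows from the strong positive recurrence of Buzzi, Crovisier and Sarig \cite{BCS}. Codings exist for flows as well \cite{BCLLY}, but a rate for a flow requires in addition a quantitative non-integrability estimate. To our knowledge, no rate of mixing was known for the measures in Theorem~\ref{A} when $\Sing\ne\emptyset$, even for Knieper's measure on a surface.

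Our second result sharpens the asymptotic formula $e^{ht}/(ht)$, proved by Ricks \cite{Ri} in nonpositive curvature and by Wu \cite{Wu} without focal points. For negatively curved surfaces it is a theorem of Pollicott and Sharp \cite{PS}. Put $h=P(0)$ and $\li(x)=\int_2^x du/\log u$.

\begin{thmx}\label{B}
Let $M$ be a closed rank 1 manifold without focal points. There is $c>0$ such that the number of regular primitive closed orbits of length at most $t$ is $\li(e^{ht})+O(e^{(h-c)t})$.
\end{thmx}

The last result upgrades the $C^1$ regularity in \cite[Theorem C]{CKP1}.

\begin{thmx}\label{C}
Under the assumptions of Theorem~\ref{A}, the function $z\mapsto P(\vp+z\psi)$ is real analytic near $0$ for every $\psi\in\cH$. If $M$ is a surface, then $q\mapsto P(q\vp^u)$ is real analytic on $(-\infty,1)$, and the equilibrium state of $q\vp^u$ is exponentially mixing for every $q<1$.
\end{thmx}

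The range $q<1$ is optimal. If the surface has $\Sing\neq\emptyset$, the pressure is positive for $q<1$ and zero for $q\ge1$ \cite{CKP1}. Moreover, Liouville measure is an equilibrium state for $q=1$, and on certain nonpositively curved surfaces it obeys superdiffusive limit laws \cite{LMM}, which rule out exponential mixing.

The paper is arranged as follows. Sections~\ref{s:dyn} and~\ref{s:geo} collect background. In Section~\ref{s:rect} we build an open cross-section whose first return map has full branches, adapting the nice sets of Rivera-Letelier \cite{RL}. In Section~\ref{s:walk} we represent $\mu$ by a random walk on $\pi_1(M)$ with an exponential moment, through a regeneration argument in the spirit of Lalley \cite{La} and Berbee \cite{Be}. Section~\ref{s:ni} is the heart of the proof. The stable derivative need not have bounded distortion when $\dim M\ge3$. Using derivatives of high order and the randomness of the walk, we show that it is nevertheless controlled on a definite proportion of the orbit segments of any prescribed size. This suffices for Dolgopyat's cancellation argument, carried out in Section~\ref{s:dolg}. The three theorems are proved in Sections~\ref{s:A}--\ref{s:C}. The constants we obtain are not effective.

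\section{Preliminaries of dynamics}\label{s:dyn}

The letters $C,c$ denote positive constants that may change from line to line. A statement depending on $n$ holds \emph{with high probability} if it fails with probability at most $Ce^{-cn}$. The shift on a sequence space is $\sigma$.

\begin{prop}\label{p:dyn}
Let $\vp:T^1M\to\R$ be continuous.
\begin{enumerate}
\item \cite{LW} The map $\mu\mapsto P_\mu(\vp)$ is upper semicontinuous. In particular equilibrium states exist.
\item \cite[proof of Theorem 9.10]{Wa}, \cite[Proposition 5.1]{BCFT} Let $\delta>0$, $t_k\to\infty$, and let $E_k$ be nonempty $(t_k,\delta)$-separated sets. Then
\[
\limsup_k\frac1{t_k}\log\sum_{v\in E_k}\exp\int_0^{t_k}\vp(f_tv)\,dt\le P_\mu(\vp)
\]
for some limit $\mu$ of convex combinations of the normalized length measures on the segments $f_{[0,t_k]}v$, $v\in E_k$.
\item \cite{LZ} The geodesic flow is topologically transitive.
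\end{enumerate}
\end{prop}

We will need two elementary covering estimates.

\begin{lem}\label{l:cover}
\begin{enumerate}
\item If $a_1,\dots,a_n\ge0$ and $\Lambda>0$, then at most $\Lambda^{-1}\sum a_k$ indices $j$ satisfy $\sum_{l<k\le j}a_k>\Lambda(j-l)$ for some $0\le l<j$.
\item Given $C_0,c_0,\ep>0$, the following holds for all large $m_0$. Let $(\cF_j)$ be a filtration and let $B_{l,j}\in\cF_j$ satisfy $\PP(B_{l,j}\mid\cF_l)\le C_0e^{-2c_0(j-l)}$. With probability at least $1-e^{-c_0\ep n/2}$, there are at most $\ep n$ indices $j\le n$ for which some $B_{l,j}$ with $0\le l\le j-m_0$ occurs.
\end{enumerate}
\end{lem}

\begin{proof}
In both cases, a greedy choice from right to left covers the indices in question by disjoint intervals $(l,j]$ of the stated kind. This gives (1). In (2), the events of a fixed family of disjoint intervals of lengths $m_i$ all occur with probability at most $\prod C_0e^{-2c_0m_i}$. The sum over families of total length at least $\ep n$ is at most $e^{-c_0\ep n}(1+\sum_{m\ge m_0}C_0e^{-c_0m})^n$.
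\end{proof}

\section{Preliminaries of manifolds without focal points}\label{s:geo}

Write $M=\Gamma\backslash X$ with $X$ simply connected, and let $\overline X=X\cup\partial X$ carry the cone topology. The geodesic of $v$ is $\gamma_v$, and $v^\pm=\gamma_v(\pm\infty)$. For $0<t\le\infty$ let $U_t(v)$ be the second fundamental form, on $v^\perp$, of the sphere or horosphere centered at $\gamma_v(-t)$. Thus $E^u(v)$ is the graph of $U_\infty(v)$. The following facts are classical \cite{Es,Go,OS}; see also \cite{LWW}.

\begin{prop}\label{p:geo}
\begin{enumerate}
\item $\overline X$ is compact, $\Gamma$ acts on it by homeomorphisms, and $(v,t)\mapsto\gamma_v(t)$ is continuous on $T^1X\times[-\infty,\infty]$. For $p\in X$ and $Q\in\overline X\setminus\{p\}$ there is a unique unit vector at $p$ pointing to $Q$, and it is continuous in $(p,Q)$.
\item Busemann functions are $C^2$. The form $U_t(v)$ is positive semidefinite and continuous on $(0,\infty]\times T^1M$. A vector $v$ is regular if and only if $U_\infty(v)+U_\infty(-v)$ is positive definite.
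\item Two distinct geodesics with the same endpoints bound a flat strip, so they are singular.
\end{enumerate}
\end{prop}

\begin{lem}\label{l:jac}
Let $T\ge2$.
\begin{enumerate}
\item Every Jacobi field satisfies $|J(t)|\le|J(0)|+|J(T)|$ on $[0,T]$. Hence two geodesic segments in $X$ of length at least $2$ with $\delta$-close endpoints stay $C\delta$-close in $T^1X$.
\item If $J$ is orthogonal, $J(0)=0$ and $|J'(0)|=1$, then $c\sqrt T\le|J(T)|\le e^{CT}$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), write $J$ as the sum of a field vanishing at $0$ and a field vanishing at $T$. Both have monotone norm.

The upper bound in (2) follows from bounded curvature. Let $S$ be the stable Jacobi field with $S(0)=J'(0)$. We have $J'=U_t(\dot\gamma)J$ and $S'=-U_\infty(-\dot\gamma)S$, and both forms lie between $0$ and $C$ for $t\ge1$. So $|J'|^2\le C\langle J',J\rangle$ and $|S'|^2\le-C\langle S',S\rangle$, which gives $\int_1^T|J'|^2\le C|J(T)|^2$ and $\int_1^T|S'|^2\le C$. Integrate the Wronskian identity $1=\langle J',S\rangle-\langle J,S'\rangle$ over $[1,T]$, using $|S|\le1$ and $|J|\le|J(T)|$. This yields $T-1\le C\sqrt T|J(T)|$.
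\end{proof}

The functions $\vp^u$ and $-\tr U_\infty$ differ by the derivative along the flow of $\frac12\log\det(I+U_\infty^2)$. They have the same integral against every invariant measure, so from now on we take $\vp^u=-\tr U_\infty$.

\section{A Markov rectangle}\label{s:rect}

\subsection{A transversal disc}
Fix a regular vector $v_0\in T^1X$ whose projection to $T^1M$ is not periodic, and let $o$ be its foot point. Give $v_0^\perp$ the Euclidean structure $U_\infty(v_0)+U_\infty(-v_0)$. For small $\rho>0$, identify the closed ball of radius $100\rho$ in $v_0^\perp$ with its image $\cD$ under $\exp_o$. Derivatives of functions on $\cD$ are taken in these Euclidean coordinates. In this subsection, $\approx$ denotes equality up to an error that tends to zero uniformly with $\rho$.

For $Q\in X$ put $u_Q=d(\cdot,Q)-d(o,Q)$. For $Q\in\partial X$ let $u_Q$ be the limiting Busemann function. For $g\in\Gamma\setminus\{e\}$ and $p,q\in\cD$ put
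\[
T(g)=d(o,go),\qquad L_g(p,q)=d(p,gq),\qquad \Mx_g=\partial_1\partial_2L_g,
\]
and let $T(e)=0$. Since $v_0$ is not periodic, we can choose $T_\rho\to\infty$ as $\rho\to0$ so that $T(g)\ge3T_\rho$ whenever $g\ne e$ and some orbit passes within $\sqrt\rho$ of both $v_0$ and $gv_0$.

The vector $\vartheta(Q)=-\nabla u_Q(0)/\rho$ is a coordinate for the direction of $Q$ seen from $o$, on each of the hemispheres around $\pm v_0$. Let $\cO_t^\pm$ be the compact set of $Q\in\overline X$ with direction in the hemisphere around $\pm v_0$, $|\vartheta(Q)|\le t$ and $d(o,Q)\ge T_\rho$. Set
\[
\cO^\pm=\cO^\pm_{20},\qquad\cW^\pm=\cO^\pm\cup\cD,\qquad\cR=\{g\in\Gamma:\ go\in\cO^+_{10},\ g^{-1}o\in\cO^-_{10}\}.
\]

\begin{lem}\label{l:disc}
The following hold for small $\rho$.
\begin{enumerate}
\item If $P\in\cO^-$ and $Q\in\cO^+$, then $\nabla^2(u_P+u_Q)\approx I$ on $\cD$. There is a unique geodesic from $P$ to $Q$. It is regular and meets $\cD$ in a single interior point $z(P,Q)$, which is continuous in $(P,Q)$.
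\item If $g\in\cR$, then on $\cD\times\cD$
\[
\|\Mx_g\|\le CT(g)^{-1/2},\qquad\|\Mx_g^{-1}\|\le e^{CT(g)},\qquad\|L_g\|_{C^k}\le e^{C_kT(g)}.
\]
Moreover $g^{\pm1}\cW^\pm\subset\cO^\pm$. This set is at distance at least $T(g)-1$ from $o$, and $\vartheta$ oscillates on it by at most $CT(g)^{-1/2}\le\frac12$.
\item Let $g\ne e$, $P\in\cO_9^-\cap g\cO_9^-$ and $Q\in\cO_9^+\cap g\cO_9^+$. If the geodesic from $P$ to $Q$ meets $\cD$ before $g\cD$, then $g\in\cR$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose $d(o,Q)\ge T_\rho$ and the direction of $Q$ from some point of $\cD$ is $\approx\pm v_0$. The forms $U_t$, $t\ge1$, are bounded, so this direction varies by $O(\rho)$ over $\cD$. Proposition~\ref{p:geo}(2) then gives
\begin{equation}\label{e:hess}
\nabla^2u_Q\approx U_\infty(\mp v_0)\quad\text{on }\cD.
\end{equation}

(1) The Hessian estimate follows from \eqref{e:hess}. The gradient of $u_P+u_Q$ at $0$ has norm at most $40\rho$, so there is a unique critical point $z$, and $|z|<50\rho$. The unit vectors at $z$ pointing to $P$ and $Q$ have opposite tangential components and point to opposite sides of $\cD$, so they are opposite. The resulting geodesic is close to $v_0$, hence regular and unique. Every point where it meets $\cD$ is critical.

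(2) Up to sign and the projections orthogonal to the geodesic from $p$ to $gq$, the matrix $\Mx_g(p,q)$ is the inverse of the map $J'(0)\mapsto J(L_g(p,q))$ on orthogonal fields with $J(0)=0$. Lemma~\ref{l:jac}(2) gives the first bound, for every $g$ with $T(g)\ge3$. As $\vartheta(gq)=-\partial_1L_g(0,q)/\rho$, the claims about $g^{\pm1}\cW^\pm$ hold for the subsets $g^{\pm1}\cD$. In particular, the geodesics from $\cD$ to $g\cD$ are almost orthogonal to both discs, which gives the second bound. The third follows from the inverse function theorem for the exponential map, since the $k$-th derivatives of $f_t$ grow at most exponentially. Finally, if $Q\in\cO^+$, then (1) applied to $(g^{-1}o,Q)$ shows that the geodesic from $o$ to $gQ$ passes through $g\cD$. This proves the claims for $g\cO^+$, and $g^{-1}\cO^-$ is symmetric.

(3) Let $z$ and $gz'$ be the crossing points. The tangent vectors there are $O(\rho)$-close to $v_0$ and $gv_0$, so $T(g)\ge3T_\rho$. The gradients of $u_Q$ and $u_{gz'}$ agree at $z$, and both functions satisfy \eqref{e:hess}. Hence $\vartheta(Q)\approx\vartheta(gz')\approx\vartheta(go)$. In the same way $\vartheta(g^{-1}P)\approx\vartheta(g^{-1}o)$.
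\end{proof}

Part (1) holds for any choice of $T_\rho\to\infty$, even if $v_0$ is periodic. Put $\theta=1/3$. We now fix $\rho$ so small that the Hessians in (1) lie between $\frac12I$ and $2I$, that $\|\Mx_g\|\le\theta/2$ and $T(g)\ge10$ on $\cR$, and that the Euclidean and Riemannian diameters of $\cD$ are less than $1/4$ and less than a tenth of the injectivity radius of $M$.

\subsection{The return map}

\begin{prop}\label{p:rect}
There are open sets $V^\pm\subset\partial X$ with $v_0^\pm\in V^\pm\subset\cO_2^\pm$, and a free semigroup $G\subset\cR$ with generating set $\cA$, having the following properties. For $g\in G$ we have $g^{\pm1}V^\pm\subset V^\pm$. Let $R$ be the set of unit vectors $v$ based on $\cD$ with $v^\pm\in V^\pm$. For $v\in R$ and $g\in\Gamma$, the orbit of $v$ meets $gR$ at a positive time if and only if $g\in G$ and $v^+\in gV^+$. This is its first return to $\Gamma R$ if and only if $g\in\cA$.
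\end{prop}

\begin{proof}
Let $B_t^\pm=\{\xi\in\partial X\cap\cO^\pm:|\vartheta(\xi)|<t\}$, and let $\cS$ consist of the $g\in\cR$ with $gB_5^+\subset B_5^+$ and $g^{-1}B_5^-\subset B_5^-$. By Lemma~\ref{l:disc}(2), $g^{\pm1}\cW^\pm\subset\cO_6^\pm$ for $g\in\cS$, so $\cS$ is a semigroup.

Let $g\neq g'$ lie in $\cS\cup\{e\}$, with $T(g)\le T(g')$. We claim that
\begin{equation}\label{e:nest}
g'B_2^+\cap gB_1^+\ne\emptyset\quad\Longrightarrow\quad g'B_2^+\subset gB_2^+.
\end{equation}
By Lemma~\ref{l:disc}(2) it suffices to show $g^{-1}g'\in\cR$. This is clear if $g=e$. Otherwise the ray from $o$ to a common point $\xi$ meets $g\cD$ and then $g'\cD$, and Lemma~\ref{l:disc}(3) applies with $P=g^{-1}o$ and $Q=g^{-1}\xi$.

Join $g,g'\in\cS\cup\{e\}$ by an edge if $gB_1^+$ meets $g'B_1^+$. If $F$ is a finite connected set of vertices and $g$ minimizes $T$ on $F$, then $FB_1^+\subset gB_2^+$. Indeed, by induction on $\#F$, each component $F'$ of $F\setminus\{g\}$ satisfies $F'B_1^+\subset g'B_2^+$ for some $g'\in F'$. This set meets $gB_1^+$, so \eqref{e:nest} applies.

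Let $V^+$ be the union of the sets $gB_1^+$ over the component of $e$. Then $B_1^+\subset V^+\subset B_2^+$. Left multiplication by $g\in\cS$ preserves edges, so $gV^+$ is contained in $V^+$ whenever it meets $V^+$. Define $V^-$ in the same way using $\cS^{-1}$, and let
\[
G=\{g\in\cS:\ gV^+\subset V^+,\ g^{-1}V^-\subset V^-\}.
\]

Suppose the orbit of $v\in R$ meets $gR$ at a positive time. Then $g\in\cR$ by Lemma~\ref{l:disc}(3). Also $g^{\pm1}V^\pm$ meets $V^\pm$, so $g\in\cS$, and hence $g\in G$. Conversely, let $g\in G$ and $v^+\in gV^+$. Since $v^-\in V^-\subset gV^-$, the orbit meets $gR$. It does so at a positive time, because $g\cD\subset\cO^+$.

Let $\cA$ be the set of elements of $G$ that are not products of two elements of $G$. By what we just proved, the factorizations of a return correspond to the earlier returns of the same vector. So $\cA$ is the set of first returns, and each $g\in G$ is a product of elements of $\cA$ in exactly one way.
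\end{proof}

Write $|g|$ for the word length of $g\in G$ over $\cA$. Let $\cU$ be the projection of $f_{(0,1)}R$ to $T^1M$. It is open.

\subsection{Generating functions}
For $g,g'\in G$ and $z=z(g^{-1}p,g'q)$ we have $L_{gg'}(p,q)=L_g(p,z)+L_{g'}(z,q)$. In particular
\[
\tfrac12\textstyle\sum T(g_i)\le T(g_1\cdots g_n)\le\sum T(g_i).
\]
Let $H$ be the Hessian in Lemma~\ref{l:disc}(1) at $z$. Differentiating the critical point equation gives
\begin{equation}\label{e:comp}
\begin{gathered}
\partial_qz=-H^{-1}\Mx_{g'}(z,q),\qquad \partial_pz=-H^{-1}\Mx_g(p,z)^{\mathsf T},\\
\Mx_{gg'}(p,q)=-\Mx_g(p,z)H^{-1}\Mx_{g'}(z,q).
\end{gathered}
\end{equation}
Thus $\|\Mx_{g_1\cdots g_n}\|\le\theta^n/2$.

For $x\in G^{\Z}$ and $i<j$ write $x_{i,j}=x_i\cdots x_{j-1}$. By Lemma~\ref{l:disc}(2), the nested sets $x_{0,n}\cO^+$ and $x_{-n,0}^{-1}\cO^-$ shrink to points $\xi(x)\in\overline{V^+}$ and $\eta(x)\in\overline{V^-}$. Let $v(x)$ be the tangent vector at $z(x)=z(\eta(x),\xi(x))$ of the geodesic joining them. Then
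\[
f_{\tau(x)}v(x)=x_0v(\sigma x),\qquad\text{where }\tau(x)=L_{x_0}(z(x),z(\sigma x)).
\]
By \eqref{e:comp}, if $x$ and $x'$ agree on $[-m,m]$, then
\begin{equation}\label{e:close}
|z(\sigma^ix)-z(\sigma^ix')|\le\theta^{m-|i|}.
\end{equation}

For $P_0,P_1\in X$ and $Q_0,Q_1\in\overline X$, define the \emph{temporal distance}
\[
\Delta(P_0,P_1;Q_0,Q_1)=u_{Q_0}(P_0)-u_{Q_0}(P_1)-u_{Q_1}(P_0)+u_{Q_1}(P_1).
\]
We compare it with
\begin{align*}
\square_g(p,p';q,q')&=L_g(p,q)-L_g(p',q)-L_g(p,q')+L_g(p',q')\\
&=\int_0^1\!\!\int_0^1\big\langle p'-p,\Mx_g\big(p+s(p'-p),q+t(q'-q)\big)(q'-q)\big\rangle\,ds\,dt.
\end{align*}

\begin{lem}\label{l:sand}
Let $g\in G$, $P_i\in\cW^-\cap X$ and $Q_j\in\cO^+$ for $i,j\in\{0,1\}$. Let the geodesic from $P_i$ to $gQ_j$ meet $\cD$ at $p_{ij}$ and $g\cD$ at $gq_{ij}$, where $p_{ij}=P_i$ if $P_i\in\cD$. Then
\[
\square_g(p_{00},p_{11};q_{00},q_{11})\le\Delta(P_0,P_1;gQ_0,gQ_1)\le\square_g(p_{01},p_{10};q_{10},q_{01}).
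\]
In particular $|\Delta(P_0,P_1;gQ_0,gQ_1)|\le\|\Mx_g\|_{C^0}$.
\end{lem}

\begin{proof}
By continuity we may assume $Q_j\in X$. We have $d(P_i,gQ_j)\le d(P_i,p)+L_g(p,q)+d(q,Q_j)$, with equality at $(p_{ij},q_{ij})$. For the upper bound, use the test points $(p_{01},q_{10})$ for $d(P_0,gQ_0)$ and $(p_{10},q_{01})$ for $d(P_1,gQ_1)$, and use equality for the other two distances. For the lower bound, exchange $Q_0$ and $Q_1$.
\end{proof}

The next lemma uses that $R$ is open. It allows us to steer a geodesic by prescribing one element of $G$.

\begin{lem}\label{l:steer}
Let $G_3=\{g\in G:|g|\ge3\}$.
\begin{enumerate}
\item If $N^\pm\subset\overline X$ are open sets meeting $V^\pm$, there is $g\in G_3$ with $g^{\pm1}\cW^\pm\subset N^\pm$.
\item There is $a_*\in G_3$ with the following property. For each $\delta>0$ there is a finite set $\cE\subset G_3$ such that, given $P\in\cO^-$ and $q\in\cD$, some $a\in\cE$ satisfies $|z(P,Q)-z(P,a_*q)|\le\delta$ for all $Q\in a\cW^+$.
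\end{enumerate}
\end{lem}

\begin{proof}
(1) By Poincar\'e recurrence for Liouville measure, some $v\in R$ with $v^\pm\in N^\pm$ is recurrent. So $f_{t_k}v=g_kv_k$ with $t_k\to\infty$, $g_k\in G$ and $R\ni v_k\to v$. The set $g_k\cW^+$ contains $v^+$ and $g_k^{-1}\cW^-$ contains $v_k^-$. By Lemma~\ref{l:disc}(2) these sets converge to $v^\pm$. Take $g=g_k^3$ with $k$ large.

(2) Extend the geodesic from $P\in\cO^-$ to $Q\in\cO^+$ to infinity. Its endpoint is continuous in $(P,Q)$, and equals $Q$ if $Q\in\partial X$. By compactness of $\cO^-$, there is a neighborhood $N^+$ of $v_0^+$ such that the endpoint lies in $V^+$ for all $P$ and all $Q\in N^+$. Choose $a_*$ with $a_*\cW^+\subset N^+$. Then each $z(P,a_*q)$ equals $z(P,\xi)$ for some $\xi\in V^+$. Cover $\overline{V^+}$ by finitely many open sets on which every $z(P,\cdot)$ oscillates by at most $\delta$, and apply (1) to those that meet $V^+$.
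\end{proof}

\section{Equilibrium states as random walks}\label{s:walk}

\subsection{The induced potential}
For $\vp\in\cH$ and $x\in\cA^\Z$ put
\[
\Phi(x)=\int_0^{\tau(x)}\vp(f_tv(x))\,dt,\qquad\Sigma_m(x)=\sum_{|k|\le m}T(x_k).
\]

\begin{lem}\label{l:var}
We have $|\Phi(x)|\le CT(x_0)$. There is $\lambda\in(0,1)$ such that $|\Phi(x)-\Phi(x')|\le C\lambda^m\Sigma_m(x)^2$ whenever $x$ and $x'$ agree on $[-m,m]$.
\end{lem}

\begin{proof}
The first bound is clear, so we may assume $m$ large. Let $t_0<0$ be the time of the crossing of index $-\lfloor m/2\rfloor$ along the orbit of $v(x)$. By \eqref{e:close} and Lemma~\ref{l:jac}(1), the two orbits are $\delta$-close on $[t_0,\tau(x)]$ and $|\tau(x)-\tau(x')|\le\delta$, where $\delta=C\theta^{m/2}$. This settles the H\"older case.

For $\vp^u$, let $U(t)$ and $\widehat U(t)$ be the forms $U_\infty$ along the two orbits. Identify the normal spaces by an isometry that depends smoothly on the pair of vectors and is the identity on the diagonal. Subtracting the Riccati equations, we find that $E=U-\widehat U$ satisfies
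\[
E'=-UE-E\widehat U+O(\delta).
\]
As $U,\widehat U\ge0$, the homogeneous equation does not increase norms. The propagator of $-U$ from $t_0$ to $t$ is the adjoint of the map $J(t)\mapsto J(t_0)$ on unstable Jacobi fields. For $t\ge0$ this map has norm at most $C\theta^{m/2}$. Indeed, \eqref{e:comp} gives this bound for fields vanishing at any earlier crossing, and unstable fields are limits of such fields. Hence $\|E(t)\|\le C\theta^{m/2}\Sigma_m(x)$ on $[0,\tau(x)]$, and we integrate the trace.
\end{proof}

The variations of $\Phi$ may be unbounded, so the usual theory of Gibbs measures does not apply directly. Call $(\Phi_m)_{m\ge0}$ an \emph{approximation} of $\vp$ if $\Phi_m(x)$ depends only on $x_{-m},\dots,x_m$, increases strictly with $m$ to $\Phi(x)$, and satisfies
\begin{equation}\label{e:approx}
\Phi(x)-\Phi_m(x)\le C\min\{T(x_0),\lambda^m\Sigma_m(x)^2\}
\end{equation}
for some $C$ and $\lambda<1$. By Lemma~\ref{l:var} and the continuity of $\Phi$, one example is
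\begin{equation}\label{e:inf}
[\vp]_m(x)=\inf\{\Phi(x'):x'=x\text{ on }[-m,m]\}-2^{-m}.
\end{equation}

Subtract a constant so that $P(\vp)=0$, and fix any approximation. Put $\phi_0=e^{\Phi_0}$ and $\phi_m=e^{\Phi_m}-e^{\Phi_{m-1}}$, so that $e^\Phi=\sum_m\phi_m$. Given $x$, attach to the positions $i\in\Z$ independent \emph{marks} $m_i\ge0$ with law
\[
\PP_x(m_i=m)=(\phi_me^{-\Phi})(\sigma^ix).
\]
\emph{Gap $j$} lies between positions $j-1$ and $j$. The mark $m_i$ \emph{covers} the $2m_i$ gaps between positions $i-m_i$ and $i+m_i$.

\begin{defn}
A \emph{cluster} is a nonempty finite marked word over $\cA$ whose marks cover all its interior gaps and no other gap. Its weight is $\bq=\prod_i\phi_{m_i}(\sigma^ix)$, which is the same for all sequences $x$ extending the word. For $g\in G$, let $\bp(g)$ be the total weight of the clusters whose underlying word is $g$.
\end{defn}

The marks $0,1,\dots,1,0$ show that $\bp>0$ on $G_3$.

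\begin{lem}\label{l:marks}
Put $Y_j=\sum_k\lambda^{|k-j|/8}T(x_k)$.
\begin{enumerate}
\item $\PP_x(m_i>m)\le C\lambda^{m/8}Y_i$, and gap $j$ is uncovered with probability at least $\exp(-CY_j^2)$.
\item Suppose $\sum_{0\le j<n}Y_j\le Kn$. With high probability, the gaps covered by $m_0,\dots,m_{n-1}$ miss at least two residue classes modulo $n$. The constants depend on $K$ but not on $x$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $\Sigma_m(\sigma^ix)\le\lambda^{-(m+|i-j|)/8}Y_j$ and $\PP_x(m_i\le m)\ge\exp(-C\lambda^m\Sigma_m(\sigma^ix)^2)$. For the first claim take $j=i$ and use $1-e^{-u}\le\sqrt u$. Gap $j$ is uncovered exactly when $m_i\le i-j$ for $i\ge j$ and $m_i\le j-1-i$ for $i<j$. Multiplying these probabilities gives the second claim.

In (2), at least half of the $j\in[0,n)$ have $Y_j\le2K$. So the expected number of uncovered gaps in $[0,n)$ is at least $5p_0n$, with $p_0=p_0(K)>0$. By (1), for a fixed small $\ep>0$ we have $\EE_x\exp(\ep m_i1_{m_i>L})\le\exp(\ep_LY_i)$, where $\ep_L\to0$ as $L\to\infty$. Hence we can fix $L$ so that, with high probability, those of $m_0,\dots,m_{n-1}$ that exceed $L$ cover at most $2p_0n$ gaps.

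Now count the gaps in $[0,n)$ not covered by the remaining ones. This number has mean at least $5p_0n$, and it changes by at most $2L$ when one mark is changed. By the bounded differences inequality it is at least $4p_0n$ with high probability. These remaining marks cover at most $2L$ gaps outside $[0,n)$. So at least $2p_0n-2L$ residue classes are missed.
\end{proof}

\begin{lem}\label{l:tail}
We have $\sum_g\bp(g)\le1$. If every equilibrium state of $\vp$ gives positive measure to $\cU$, then $\sum_g\bp(g)e^{\ep T(g)}<\infty$ for some $\ep>0$.
\end{lem}

\begin{proof}
By Lemma~\ref{l:steer}(1), fix $g_*\in G$ with $\partial X\cap g_*^{\pm1}\cO^\pm\subset V^\pm$. Let $x^g\in\cA^\Z$ spell $\cdots g_*g_*\,g\,g_*g_*\cdots$, with $g$ starting at position $0$. Then $v(x^g)\in R$, and its successive returns spell $x^g$. Put $W(g)=\exp\sum_{0\le i<|g|}\Phi(\sigma^ix^g)$.

Consider the $g$ with $t\le T(g)<t+1$. If the projected orbits of $v(x^g)$ and $v(x^{g'})$ stay $\delta$-close for time $t$, with $\delta$ small and fixed, then $d(go,g'o)\le C$. So these $g$ split into boundedly many classes, each of which gives a $(t,\delta)$-separated set. By Proposition~\ref{p:dyn}(2),
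\begin{equation}\label{e:all}
\sum_{g\in G}W(g)e^{-\ep T(g)}<\infty\quad\text{for every }\ep>0.
\end{equation}
If we keep only the $g$ with $T(g)>K|g|$, the limit measures satisfy $\mu(\cU)\le1/K$. Under the extra hypothesis, upper semicontinuity gives $\sup\{P_\mu(\vp):\mu(\cU)\le1/K\}<0$ for some $K$. For this $K$,
\begin{equation}\label{e:rare}
\sum_{T(g)>K|g|}W(g)e^{\ep T(g)}<\infty\quad\text{for some }\ep>0.
\end{equation}

Distinct sequences of clusters spelling $g$ are distinct markings of $g$, so $\sum_k\bp^{*k}(g)\le W(g)$. As $T$ is subadditive, \eqref{e:all} forces $\sum\bp(g)e^{-\ep T(g)}<1$ for every $\ep>0$. This is the first assertion. If $T(g)\le K|g|$, then Lemma~\ref{l:marks}(2) applies to $x^g$ with $n=|g|$ and a larger constant. A cluster covers all residue classes but one, so $\bp(g)\le Ce^{-cT(g)}W(g)$. Together with \eqref{e:all} and \eqref{e:rare}, this gives the second assertion.
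\end{proof}

\subsection{Identification of the equilibrium state}

\begin{prop}\label{p:walk}
Let $\mu$ be an ergodic equilibrium state with $\mu(\cU)>0$. Then $\sum\bp(g)=1$, and $\mu$ is the normalized image of $\bp^\Z\times dt$ on $\{(x,t):0\le t<\tau(x)\}$ under $(x,t)\mapsto f_tv(x)$. Moreover $\mu$ is fully supported.
\end{prop}

\begin{proof}
The measure $\mu$ induces an ergodic probability measure for the first return map to $R$. A vector of $R$ with itinerary $x\in\cA^\Z$ equals $v(x)$, so we may view this as a measure $\nu$ on $\cA^\Z$. The formulas of Kac and Abramov give $\int T(x_0)\,d\nu<\infty$ and $h(\nu)+\int\Phi\,d\nu=0$.

Let $\widehat\nu=\int\PP_x\,d\nu(x)$ be the law of the marked sequence. It is ergodic, being a factor of the product of $\nu$ with an independent process. By Lemma~\ref{l:marks}(1), $m_0$ has finite mean, hence finite entropy. The marks are independent given $x$, so
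\[
h(\widehat\nu)=h(\nu)+\int(\Phi-\log\phi_{m_0})\,d\widehat\nu=-\int\log\phi_{m_0}\,d\widehat\nu,
\]
and $\log\phi_{m_0}$ is integrable. By Lemma~\ref{l:marks}(1) again, gap $0$ is uncovered with positive probability. Induce on this event and cut at all uncovered gaps. We obtain a stationary law $\nu'$ on sequences $(\omega_i)$ of clusters, with $h(\nu')=-\int\log\bq(\omega_0)\,d\nu'<\infty$. On the other hand, writing $\mathrm H$ for Shannon entropy, Jensen's inequality gives
\[
h(\nu')\le\mathrm H(\omega_0)\le-\int\log\bq(\omega_0)\,d\nu'+\log\sum_\omega\bq(\omega).
\]
The last term is at most $0$ by Lemma~\ref{l:tail}, so equality holds throughout. Thus $\sum\bq=1$ and the $\omega_i$ are independent with law $\bq$. Forgetting the marks gives the description of $\mu$.

Prescribing $x_{-1}$ and $x_0$ by Lemma~\ref{l:steer}(1) puts $v(x)$ in any given open subset of $R$. So the support of $\mu$ contains $\cU$, and by transitivity it is $T^1M$.
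\end{proof}

\begin{lem}\label{l:per}
No equilibrium state of $\vp\in\cH$ is carried by a regular closed orbit.
\end{lem}

\begin{proof}
Let $w\in T^1X$ project to a regular closed orbit. Such an orbit is hyperbolic. Take a disc $\cD_w$ at $w$ as in Lemma~\ref{l:disc}(1), and a vector $v$ near $w$ with $v^+\ne w^+$. By transitivity there are $v_k\to v$, $t_k\to\infty$ and $g_k\in\Gamma$ with $g_k^{-1}f_{t_k}v_k\to w$. The foot points $p_k$ of $v_k$ satisfy $g_k^{-1}p_k\to w^-$, so the ray from $p_k$ to $g_kw^+$ meets $g_k\cD_w$. By Lemma~\ref{l:jac}(2), $g_kw^+\to v^+$.

For large $k$, Lemma~\ref{l:disc}(1) therefore joins $w^-$ to $g_kw^+\ne w^+$ by a regular geodesic. Its projection converges to the closed orbit in both directions, by Proposition~\ref{p:geo}(3). Being regular, it is a transverse homoclinic orbit. So the closed orbit is a proper subset of a hyperbolic basic set, on which $\vp$ is H\"older. The unique equilibrium state on that set is fully supported on it \cite{BR}, and thus has larger $P_\mu(\vp)$ than the periodic measure.
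\end{proof}

\begin{thm}\label{t:unique}
Every $\vp\in\cH$ has at most one ergodic equilibrium state with $\mu(\Reg)>0$. If $\vp$ has the pressure gap, it has a unique equilibrium state. This measure is fully supported and is given by Proposition~\ref{p:walk}, and $\bp$ has an exponential moment. The last two statements hold for every choice of rectangle and approximation.
\end{thm}

\begin{proof}
By Lemma~\ref{l:per}, the support of such a measure contains a regular vector that is not periodic. Using it as $v_0$ in Proposition~\ref{p:walk} shows that the measure is fully supported. Hence Proposition~\ref{p:walk} applies to all such measures with any one rectangle, and they coincide. Under the pressure gap, almost every ergodic component of an equilibrium state is of this kind. Proposition~\ref{p:dyn}(1) and Lemma~\ref{l:tail} finish the proof.
\end{proof}

\section{The non-integrability property}\label{s:ni}

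From now on $\vp$ has the pressure gap. A \emph{letter} is an element of $\cB=\{g:\bp(g)>0\}\supset G_3$, and a \emph{word} is a finite sequence of letters. A word also denotes its product in $G$. Let $x_0,\dots,x_{n-1}$ be independent with law $\bp$, let $\cF_l$ be generated by $x_0,\dots,x_{l-1}$, and put $T_l=T(x_l)$. By the exponential moment, the law of large numbers holds with high probability for any fixed function of $T_l$ of at most linear growth.

Lemma~\ref{l:sand} bounds the temporal distance across a word $w$ by $\|\Mx_w\|_{C^0}$. Our aim is to find many subwords on which this bound is attained up to a constant, in a stable way.

\subsection{Sizes of subwords}
Let $0\le s\le i<j\le t\le n$ and $p,q\in\cD$. The segment from $p$ to $x_{s,t}q$ passes through points $x_{s,l}z_l$ with $z_l\in\cD$, where $z_s=p$ and $z_t=q$. Define
\[
N(s,i,j,t)=\max_{p,q}\|\Mx_{x_{i,j}}(z_i,z_j)\|,\qquad N(s,i,i,t)=1.
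\]
This does not increase when $[s,t]$ is enlarged. By \eqref{e:comp} and Lemma~\ref{l:disc}(2), there is $C_*$ such that, whenever the terms are defined,
\begin{equation}\label{e:ratio}
e^{-C_*T_j}\le\frac{N(s,i,j+1,t)}{N(s,i,j,t)}\le\theta,\qquad e^{-C_*T_{i-1}}\le\frac{N(s,i-1,j,t)}{N(s,i,j,t)}\le\theta.
\end{equation}

Fix one of the two rules $s=i$ or $s=0$. For a parameter $0<\kappa\le1/8$ put
\[
A_{i,j}=N(s,i,j,n),\qquad S_{i,j}=N(s,i,j,j),\qquad\tS_{i,j}=\max_{i\le l\le j}\kappa^{j-l}S_{i,l}.
\]
So $A$ uses the actual continuation after time $j$, while $S$ is a maximum over the whole disc. The last two quantities are $\cF_j$-measurable. By \eqref{e:ratio},
\begin{equation}\label{e:tS}
\begin{gathered}
A_{i,j}\le S_{i,j}\le\tS_{i,j},\qquad\tS_{i-1,j}\le\theta\tS_{i,j},\\
\tS_{i,j+1}=\max\{\kappa\tS_{i,j},S_{i,j+1}\}\le\theta\tS_{i,j}.
\end{gathered}
\end{equation}

Fix $p\in\cD$. For $i<j$, consider the segment from $p$ to $x_{s,j}q$. Put $h_{i,j}(q)=z_i$ if $s<i$, and $h_{i,j}(q)=\partial_1L_{x_{i,j}}(p,q)$ if $s=i$. In both cases
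\begin{equation}\label{e:h}
\tfrac12\|\Mx_{x_{i,j}}(z_i,q)\|\le\|\nabla h_{i,j}(q)\|\le2\|\Mx_{x_{i,j}}(z_i,q)\|.
\end{equation}

\begin{lem}\label{l:smooth}
For each $\kappa$ there is $\ep_\kappa>0$, and for each $K\ge1$ there is then $K'$, with the following property. If
\begin{equation}\label{e:temp}
T_l\le K+\ep_\kappa(j-l)\quad\text{for all }0\le l<j,
\end{equation}
then $\|\nabla^2h_{i,j}\|_{C^0}\le K'\tS_{i,j}$ for all $i<j$ and all $p$.
\end{lem}

\begin{proof}
All norms in this proof are suprema over $\cD$. Choose $k\ge3$ with $8\theta^k\le\kappa$, and put $B_l=\exp(K+\ep_\kappa(j-l))\ge e$. The exponents $C$ below depend on $k$, but not on $K$ or on $\ep_\kappa\le1$. We choose $\ep_\kappa$ so that $e^{C\ep_\kappa}\le2$ for each of the finitely many exponents that occur.

For $l>s$ let $u_l=L_{x_{s,l}}(p,\cdot)$ and $\zeta_l(q)=z(x_{s,l}^{-1}p,x_lq)$. The first and second derivatives of $u_l$ are uniformly bounded, $\|\nabla\zeta_l\|\le\theta$, and
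\[
\nabla u_l(\zeta_l(q))+\partial_1L_{x_l}(\zeta_l(q),q)=0,\qquad\nabla u_{l+1}(q)=\partial_2L_{x_l}(\zeta_l(q),q).
\]
We claim that $\|\nabla^m\zeta_l\|$ and $\|\nabla^{m+1}u_l\|$ are at most $B_l^C$ for $1\le m\le k$ and $s<l<j$. Let $m\geq2$, and assume this for smaller $m$. Differentiate both identities $m$ times. The coefficient of $\nabla^m\zeta_l$ is $H$ in the first and $\Mx_{x_l}^{\mathsf T}$ in the second. Using Lemma~\ref{l:disc}(2) for the derivatives of $L_{x_l}$, we get
\[
\|\nabla^m\zeta_l\|\le2\theta^m\|\nabla^{m+1}u_l\|+B_l^C,\qquad\|\nabla^{m+1}u_{l+1}\|\le\tfrac\theta2\|\nabla^m\zeta_l\|+B_l^C.
\]
So $\|\nabla^{m+1}u_{l+1}\|\le\theta\|\nabla^{m+1}u_l\|+B_l^C$, and initially $\|\nabla^{m+1}u_{s+1}\|\le B_s^C$. Since $\theta e^{C\ep_\kappa}\le2/3$, summing a geometric series proves the claim.

Write $h_l=h_{i,l}$. Then $h_{l+1}=h_l\circ\zeta_l$ for $l>i$, and $\|\nabla^kh_{i+1}\|\le B_i^C$. On the ball $\cD$ we have the interpolation inequality
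\[
\|\nabla^mh\|\le\delta\|\nabla^kh\|+C\delta^{-k}\|\nabla h\|\qquad(1\le m<k,\ 0<\delta\le1).
\]
Together with the chain rule and \eqref{e:h}, it gives
\[
\|\nabla^kh_{l+1}\|\le\theta^k\|\nabla^kh_l\|+B_l^C\max_{1\le m<k}\|\nabla^mh_l\|\le2\theta^k\|\nabla^kh_l\|+B_l^{C'}S_{i,l}.
\]
Iterating, and using $S_{i,l}\le\kappa^{l-j}\tS_{i,j}$, we obtain
\[
\|\nabla^kh_j\|\le\sum_{l=i}^{j-1}(2\theta^k)^{j-1-l}B_l^{C'}S_{i,l}\le\frac{e^{C'K}}{2\theta^k}\,\tS_{i,j}\sum_{m\ge1}\Big(\frac{4\theta^k}{\kappa}\Big)^m.
\]
The series converges, and one more interpolation bounds $\nabla^2h_j$.
\end{proof}

\subsection{Control of distortion}
The next proposition rests on a dichotomy. At a typical time, either some letter from a finite list steers the orbit to a place where $\|\Mx\|$ is comparable to $\tS$, or the letter $a_*$ makes $\tS$ drop by the very small factor $\kappa$. Either way, the ratio $\tS/A$ is unlikely to stay large for long.

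\begin{prop}\label{p:dist}
For each $\ep>0$ there are $\kappa$ and $K_1$ such that the following holds for both rules, with high probability, uniformly in $\beta>0$. For all but $3\ep n$ indices $j\in[1,n]$, every $i<j$ with $A_{i,j}\le\beta$ satisfies
\[
\tS_{i,j}\le K_1\beta\qquad\text{and}\qquad\|\nabla^2h_{i,j}\|_{C^0}\le K_1\beta\ \text{ for all }p.
\]
\end{prop}

\begin{proof}
\emph{Choice of constants.} By Lemma~\ref{l:cover}(1) there is $\Lambda$ such that, with high probability, all but $\ep n$ indices $j$ satisfy
\begin{equation}\label{e:i}
C_*\sum_{l\le k<j}T_k\le\Lambda(j-l)\quad\text{for all }l<j.
\end{equation}
Let $a_*$ be as in Lemma~\ref{l:steer}(2), and put $p_*=\bp(a_*)$. Choose $\kappa\le1/8$ with $\log(1/\kappa)\ge20\Lambda/p_*$. Call $j$ \emph{tempered} if it satisfies \eqref{e:temp}. At most $\ep_\kappa^{-1}\sum_l(T_l-K)^+$ indices are not tempered. So we can fix $K$ such that, with high probability, all but $\ep n$ indices $j$ satisfy
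\begin{equation}\label{e:ii}
\text{at least half of the indices in }(l,j]\text{ are tempered, for all }l<j.
\end{equation}
Such a $j$ is itself tempered. Take $K'$ from Lemma~\ref{l:smooth}, and $\cE$ from Lemma~\ref{l:steer}(2) with $\delta=\kappa/(4K')$. By Lemma~\ref{l:smooth}, only the bound on $\tS_{i,j}$ needs proof.

\emph{The dichotomy.} Put $E_{i,k}=\tS_{i,k}/A_{i,k}\ge1$. Then $E_{i,i}=1$ and $E_{i,k+1}\le e^{C_*T_k}E_{i,k}$. Let $k\in(i,n)$ be tempered. Call $k$ \emph{active} for $i$ if the choice $x_k=a_*$ would give $S_{i,k+1}>\kappa\tS_{i,k}$, and \emph{passive} otherwise. This is determined by $\cF_k$. By \eqref{e:tS},
\begin{equation}\label{e:passive}
k\text{ passive and }x_k=a_*\quad\Longrightarrow\quad E_{i,k+1}\le\kappa e^{C_*T_k}E_{i,k}.
\end{equation}
Suppose $k$ is active. By \eqref{e:comp} and \eqref{e:h} there are $p,q\in\cD$ such that $\|\nabla h_{i,k}\|\ge\kappa\tS_{i,k}/2$ at $z(P,a_*q)$, where $P=x_{s,k}^{-1}p$. Let $a(i,k)\in\cE$ be the letter that Lemma~\ref{l:steer}(2) assigns to $(P,q)$. It is $\cF_k$-measurable. If $x_k=a(i,k)$, then every segment from $p$ to $x_{s,n}\cD$ has $z_k$ within $\delta$ of $z(P,a_*q)$. By Lemma~\ref{l:smooth}, $\|\nabla h_{i,k}(z_k)\|\ge\kappa\tS_{i,k}/4$, and so $A_{i,k}\ge\kappa\tS_{i,k}/8$. Thus
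\begin{equation}\label{e:active}
k\text{ active and }x_k=a(i,k)\quad\Longrightarrow\quad E_{i,k}\le\kappa^{-2}.
\end{equation}

\emph{Long excursions are unlikely.} Let $m_0$ be large and put $K_1=\kappa^{-2}e^{\Lambda m_0}$. Suppose that $j$ satisfies \eqref{e:i} and \eqref{e:ii}, that $A_{i,j}\le\beta$, and that $\tS_{i,j}>K_1\beta$. Let $l\in[i,j)$ be the last index with $E_{i,l}\le\kappa^{-2}$, and put $m=j-l$. Since $K_1<E_{i,j}\le\kappa^{-2}e^{\Lambda m}$, we have $m>m_0$. Also
\begin{equation}\label{e:level}
\beta\le\tS_{i,l}\le\kappa^{-2}e^{\Lambda m}\beta,
\end{equation}
because $\tS_{i,j}\le\tS_{i,l}\le\kappa^{-2}A_{i,l}\le\kappa^{-2}e^{\Lambda m}A_{i,j}$. If $x_k=a_*$ at $N$ passive indices in $(l,j)$, then $1\le\kappa^{N-2}e^{\Lambda m}$ by \eqref{e:passive}. So $N\le2+p_*m/20\le p_*m/10$. The interval $(l,j)$ contains at least $2m/5$ tempered indices. In view of \eqref{e:active}, one of the following holds:
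\begin{itemize}
\item[(a)] $(l,j)$ contains at least $m/5$ active indices, and $x_k\ne a(i,k)$ at all of them;
\item[(b)] $(l,j)$ contains at least $m/5$ passive indices, and $x_k=a_*$ at no more than $p_*m/10$ of them.
\end{itemize}

Let $B_{l,j}\in\cF_j$ be the event that some $i\le l$ satisfies \eqref{e:level} together with (a) or (b). The set of $i$ satisfying \eqref{e:level} is $\cF_l$-measurable, and has at most $Cm$ elements by \eqref{e:tS}. The letter $x_k$ is independent of $\cF_k$. So for each such $i$, given $\cF_l$, case (a) has probability at most $(1-\min_\cE\bp)^{m/5}$, and case (b) has probability at most $e^{-cm}$ by Chernoff's bound. Hence $\PP(B_{l,j}\mid\cF_l)\le C_0e^{-2c_0m}$, with constants independent of $\beta$, $n$ and $m_0$. Lemma~\ref{l:cover}(2) now determines $m_0$ and completes the proof.
\end{proof}

The proposition also holds with time reversed, that is, for $-v_0$ and the sequence $x_{n-1}^{-1},\dots,x_0^{-1}$. We now combine the two directions. For a word $w=w_0\cdots w_{k-1}$ put
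\[
\tS(w)=\max\Big\{\kappa^k,\ \max_{1\le l\le k}\kappa^{k-l}\|\Mx_{w_0\cdots w_{l-1}}\|_{C^0}\Big\},\qquad\tS(\emptyset)=1.
\]
This is $\tS_{i,j}$ for the rule $s=i$.

\begin{defn}
Given $\kappa$ and $K_2$, a nonempty word $w$ is \emph{$\beta$-good} if $\tS(w)\le K_2\beta$, $\|\Mx_w\|_{C^1}\le K_2\beta$, and there are $\eta\in V^-$ and $\xi\in V^+$ with
\[
\big\|\Mx_w\big(z(\eta,w\xi),z(w^{-1}\eta,\xi)\big)\big\|\ge\beta/K_2.
\]
\end{defn}

\begin{prop}\label{p:good}
There are $\kappa$ and $K_2\ge1$ such that the following holds with high probability, uniformly for small $\beta$ and $n\ge4\log(1/\beta)+4$. A $\beta$-good subword begins at no fewer than $n/8$ of the positions $i\le n/2$.
\end{prop}

\begin{proof}
For $n/4\le i\le n/2$, let $j(i)$ be the first $j$ with $N(0,i,j,n)\le\beta$. By \eqref{e:ratio}, $j=j(i)$ satisfies $j\le3n/4$ and
\[
e^{-C_*T_{j-1}}\beta\le N(0,i,j,n)\le\beta.
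\]
By \eqref{e:ratio} again, a given $j$ arises from at most $C_*T_{j-1}+1$ indices $i$. Fix $T_*$ so that, with high probability, $\sum_l(C_*T_l+1)1_{T_l>T_*}\le n/40$. Discard the $i$ with $T_{j(i)-1}>T_*$.

Choose $\ep$ with $6\ep(C_*T_*+2)\le1/40$, and apply Proposition~\ref{p:dist} four times. The rule $s=0$ at level $\beta$, in the two time directions, gives
\[
N(0,i,j,j)\le K_1\beta,\qquad N(i,i,j,n)\le K_1\beta.
\]
The rule $s=i$ at level $K_1\beta$, in the two time directions, then bounds $\tS(w)$, $\partial_2\Mx_w$ and $\partial_1\Mx_w$ by $K_1^2\beta$, where $w=x_{i,j}$. These applications exclude at most $6\ep n$ values of $i$ and $6\ep n$ values of $j$, hence at most $n/40$ further indices $i$. At least $n/8$ remain.

Finally, compare a segment realizing $N(0,i,j,n)$ with a geodesic from $V^-$ to $x_{0,n}V^+$. By \eqref{e:comp}, their points $z_i,z_j$ differ by at most $\theta^{n/4}\le\beta$. So along the latter geodesic $\|\Mx_w\|\ge e^{-C_*T_*}\beta-CK_1^2\beta^2$, which gives the last condition for small $\beta$.
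\end{proof}

We fix these values of $\kappa$ and $K_2$.

\begin{prop}\label{p:uni}
There are $\delta>0$ and a finite set $\cE'\subset\cB$ with the following property. If $\beta$ is small and $w$ is $\beta$-good, there are $a_0,a_1,a_0',a_1'\in\cE'$ such that
\[
|\Delta(P_0,P_1;wQ_0,wQ_1)|\ge\delta\beta
\]
for all $P_i\in X\cap a_i^{-1}\cW^-$ and all $Q_j\in a_j'\cW^+$.
\end{prop}

\begin{proof}
Otherwise there are $\beta_k\to0$ and $\beta_k$-good words $w_k$ for which the conclusion fails with $\delta=1/k$ and with $\cE'$ the first $k$ letters in an enumeration of $\cB$. Since $\Mx_{w_k}\to0$, we have $T(w_k)\to\infty$. Pass to a subsequence along which $w_k\cW^+$ converges to a point $\xi_\infty$, $w_k^{-1}\cW^-$ converges to a point $\eta_\infty$, and $\Mx_{w_k}/\beta_k$ converges uniformly to some $\Mx$. The last is possible by the Arzel\`a--Ascoli theorem. Then $\square_{w_k}/\beta_k$ converges uniformly to the corresponding double integral $\square$ of $\Mx$.

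Put $Z^-=z(V^-,\xi_\infty)$ and $Z^+=z(\eta_\infty,V^+)$. These sets are open. For instance, $Z^-$ consists of the interior points of $\cD$ whose geodesic to $\xi_\infty$ comes from $V^-$. By goodness, $\Mx$ is nonzero at some point of the closure of $Z^-\times Z^+$, hence at some point of $Z^-\times Z^+$. Near that point we find $p_i=z(\eta_i,\xi_\infty)$ and $q_j=z(\eta_\infty,\xi_j)$, with $\eta_i\in V^-$ and $\xi_j\in V^+$, such that $\square(p_0,p_1;q_0,q_1)\ne0$.

By Lemma~\ref{l:steer}(1), choose letters for which $a_i^{-1}\cW^-$ is very close to $\eta_i$ and $a_j'\cW^+$ is very close to $\xi_j$. For large $k$, the points $p_{ij}=z(P_i,w_kQ_j)$ and $q_{ij}=z(w_k^{-1}P_i,Q_j)$ are then as close as we wish to $p_i$ and $q_j$. So both bounds in Lemma~\ref{l:sand}, divided by $\beta_k$, are close to $\square(p_0,p_1;q_0,q_1)$. This contradicts the choice of $w_k$.
\end{proof}

\section{The Dolgopyat estimate}\label{s:dolg}

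Let $\Omega=\cB^{\mathbb N}$ carry the product measure $\PP$, and write $[w]$ for the cylinder of a word $w$. Put $\dd(y,y')=\tS(w)$, where $w$ is the longest common prefix of $y\ne y'$. By \eqref{e:tS}, this is an ultrametric of diameter at most $1$, and $\dd(ay,ay')\le\theta\dd(y,y')$. As roof function we use the Busemann cocycle $r(y)=-u_{\xi(y)}(y_0o)$. For a word $v$ of $n$ letters, its Birkhoff sum is $r_n(vy)=u_{\xi(y)}(v^{-1}o)$, and
\begin{equation}\label{e:roof}
|r_n(vy)-T(v)|\le\tfrac12,\qquad|r_n(vy)-r_n(vy')|\le\dd(y,y').
\end{equation}
The first bound holds because the ray from $v^{-1}o$ to $\xi(y)$ meets $\cD$. The second follows from the first if $y_0\ne y_0'$, and otherwise from Lemma~\ref{l:sand} with $P_0=v^{-1}o$ and $P_1=o$.

The transfer operators
\[
\cL_sF(y)=\sum_{a\in\cB}\bp(a)e^{-sr(ay)}F(ay)
\]
act on Lipschitz functions, normed by $\|F\|=\max\{\|F\|_\infty,\Lip F\}$. They are holomorphic in a strip $|\re s|\le\ep_0<1$, where by \eqref{e:roof}
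\begin{equation}\label{e:LY}
\begin{aligned}
\|\cL_s^nF\|_\infty&\le e^{C|\re s|n}\|F\|_\infty,\\
\Lip\cL_s^nF&\le e^{C|\re s|n}\big(|s|\,\|F\|_\infty+\theta^n\Lip F\big).
\end{aligned}
\end{equation}

\begin{thm}\label{t:dolg}
There are $\ep,C,b_0>0$ such that $\|\cL_s^n\|\le C|s|^Ce^{-\ep n}$ for all $n\ge0$, whenever $|\re s|\le\ep$ and $|\im s|\ge b_0$.
\end{thm}

The proof follows the method of majorants of \cite{Do}. As in \cite{St,TZ}, cancellation is required only at some of the times. Let $b$ be real with $|b|$ large, and put $\beta=1/(K_2|b|)$ and $\dd_b=|b|\dd$. A good word then satisfies
\begin{equation}\label{e:size}
K_2^{-2}\le|b|\tS(w)\le1.
\end{equation}
A good word is \emph{minimal} if it has no shorter good prefix. The cylinders of minimal good words are disjoint. Say that a bounded function $H>0$ \emph{dominates} $F$ if $|F|\le H$ and, whenever $\dd_b(y,y')\le1$,
\[
H(y')\le e^{\dd_b(y,y')}H(y),\qquad|F(y)-F(y')|\le4\dd_b(y,y')H(y).
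\]

\begin{lem}\label{l:step}
For every large $N_0$ there is $\gamma>0$, independent of $b$, with the following property. Suppose $H$ dominates $F$ and $N_0\le N\le32N_0$. Then $\cL_{\ii b}^NF$ is dominated by a function $H'$ with
\[
(H')^2\le(1-\gamma1_J)\,\cL_0^N(H^2),
\]
where $J$ consists of one cylinder $[wa']$, with $a'\in\cE'$, for each minimal good word $w$.
\end{lem}

\begin{proof}
Fix a minimal good word $w$, with letters $a_i,a_j'$ from Proposition~\ref{p:uni}. Let $v_i=a_*^{N-1}a_i$. These words are distinct, since the lower bound in that proposition forces $a_0\ne a_1$. On $[w]$ define
\[
F_i(y)=\PP[v_i]e^{-\ii br_N(v_iy)}F(v_iy),\qquad H_i(y)=\PP[v_i]H(v_iy).
\]
We claim that there are $i,j\in\{0,1\}$ such that
\begin{equation}\label{e:cancel}
|F_0+F_1|\le H_0+H_1-\gamma_0H_i\quad\text{on }[wa_j'],
\end{equation}
where $\gamma_0\in(0,K_2^{-2}/4]$ is a constant.

The cylinders $[v_iw]$ have $\dd_b$-diameter at most $\theta^N$. If $|F_i|\le H_i/2$ at some point, then $|F_i|\le3H_i/4$ on all of $[w]$, and \eqref{e:cancel} holds. Otherwise the argument of $F$ varies by at most $16\theta^N$ on each $[v_iw]$. Put $\delta'=\delta/K_2$. Between any $y\in[wa_0']$ and $y'\in[wa_1']$, the function $b\,r_N(v_0\,\cdot)-b\,r_N(v_1\,\cdot)$ changes by
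\[
b\,\Delta(v_0^{-1}o,v_1^{-1}o;\xi(y),\xi(y')).
\]
This has modulus in $[\delta',2]$, by Proposition~\ref{p:uni}, \eqref{e:roof} and \eqref{e:size}. So for large $N_0$, the angle between $F_0$ and $F_1$ is at least $\delta'/4$ throughout one of the two cylinders. There
\[
|F_0+F_1|\le|F_0|+|F_1|-c\,\delta'^2\min\{|F_0|,|F_1|\}.
\]
One of the functions $H_i$ is at most twice the other throughout $[w]$. For this $i$ the minimum is at least $H_i/4$, and the claim follows.

Let $J$ be the union of the selected cylinders $[wa_j']$. Let $\chi=1-\gamma_0$ on the union of the selected cylinders $[v_iwa_j']$, and $\chi=1$ elsewhere. Put $H'=\cL_0^N(\chi H)$ and $F'=\cL_{\ii b}^NF$. By \eqref{e:cancel}, $|F'|\le H'$. If $t=\dd_b(y,y')\le1$, then \eqref{e:roof} gives
\[
|F'(y)-F'(y')|\le(1+4\theta^N)\,t\,\cL_0^NH(y)\le4tH'(y).
\]
If $\chi(vy)\ne\chi(vy')$ for some word $v$ of $N$ letters, then the common prefix of $y$ and $y'$ is a prefix of a good word, so $t\ge K_2^{-2}\ge4\gamma_0$. In all cases, therefore, $\chi(vy')\le e^{t/2}\chi(vy)$. It follows that $H'(y')\le e^{t/2+\theta^Nt}H'(y)\le e^tH'(y)$. Finally $(H')^2\le\cL_0^N(\chi^2)\,\cL_0^N(H^2)$, and $\cL_0^N(\chi^2)\le1-\gamma1_J$ for $\gamma=\gamma_0\,\bp(a_*)^{32N_0}\min_{\cE'}\bp$.
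\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:dolg}]
Fix $N_0$ as in Lemma~\ref{l:step} with $\theta^{N_0}<K_2^{-2}$, and let $n\ge4\log(1/\beta)+4$.

\emph{Choice of times.} Cut $[0,n]$ into blocks of $16N_0$ integers, ignoring the remainder. In each block choose one of the last $15N_0$ integers, uniformly and independently. This gives times $t_1<\dots<t_k$, and we put $t_0=0$. All differences $t_l-t_{l-1}$ lie in $[N_0,32N_0]$. Let $I(y)$ be the number of $l\ge1$ such that a good subword of $y$ begins at $t_l$. If $y$ satisfies the conclusion of Proposition~\ref{p:good}, then $I(y)$ is a sum of independent indicators with mean at least $n/(240N_0)$. By Chernoff's bound and Fubini's theorem, we can fix the times so that
\[
\PP\big(I<n/(480N_0)\big)\le Ce^{-cn}.
\]

\emph{Decay in $L^2$.} Put $\|F\|_b=\max\{\|F\|_\infty,\Lip F/|b|\}$, and suppose $\|F\|_b\le1$. Then $1$ dominates $F$. Apply Lemma~\ref{l:step} successively with $N=t_l-t_{l-1}$, obtaining sets $J_l$. Since $\cL_0$ is dual to composition with $\sigma$,
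\[
\int|\cL_{\ii b}^nF|^2\,d\PP\le\int|\cL_{\ii b}^{t_k}F|^2\,d\PP\le\EE Z,\qquad Z=\prod_{l=1}^k(1-\gamma1_{J_l}\circ\sigma^{t_l}).
\]
For each $j$ there is at most one $l$ such that $y_{t_l}\cdots y_{j-1}$ is a minimal good word, by \eqref{e:tS}, \eqref{e:size} and the choice of $N_0$. This $l$ is determined by $y_0,\dots,y_{j-1}$, and so is the letter $y_j\in\cE'$ that would put $\sigma^{t_l}y$ in $J_l$. Conditioning successively gives $\EE[Z(1-\gamma\min_{\cE'}\bp)^{-I}]\le1$. Since $Z\le1$, we conclude that $\EE Z\le Ce^{-cn}$.

\emph{Decay in norm.} By \eqref{e:LY}, $\Lip\cL_{\ii b}^nF\le2|b|$. Hence
\[
|\cL_{\ii b}^{2n}F|\le\cL_0^n|\cL_{\ii b}^nF|\le\int|\cL_{\ii b}^nF|\,d\PP+2|b|\theta^n\le Ce^{-cn}.
\]
Another use of \eqref{e:LY} gives $\|\cL_{\ii b}^{3n}\|_b\le Ce^{-cn}$.

\emph{Leaving the imaginary axis.} Take $n=\lceil5\log|b|\rceil$, and consider the subharmonic function $\log\|\cL_s^{3n}\|_b$ on the disc $|s-\ii b|\le\ep_0$. For large $|b|$ it is at most $-cn$ on the vertical diameter, and it is at most $Cn$ everywhere by \eqref{e:LY}. The two constants theorem on each half disc shows that it is at most $-cn/2$ when $|s-\ii b|\le\ep$, for some $\ep>0$ independent of $b$. Write an arbitrary power as a multiple of $3n$ plus a remainder, and bound the remainder by \eqref{e:LY}. This proves the theorem.
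\end{proof}

Fix $y_*\in\Omega$, and define $\cK_{s,m}F=\sum_wF(wy_*)\cL_s^m1_{[w]}$, where $w$ ranges over words of $m$ letters. By \eqref{e:roof},
\begin{equation}\label{e:K}
\sum_w\|\cL_s^m1_{[w]}\|+\theta^{-m}\|\cL_s^m-\cK_{s,m}\|\le C(1+|s|)e^{C|\re s|m}.
\end{equation}

\begin{cor}\label{c:res}
For real $b\ne0$, the spectral radius of $\cL_{\ii b}$ is less than $1$. For $s$ near $0$, $\cL_s$ has a simple eigenvalue $\omega(s)$ with $\omega(0)=1$ and $\omega'(0)=-\EE r$, and the rest of its spectrum lies in $\{|z|\le2/5\}$. In some strip $|\re s|\le\ep$, the operator $(1-\cL_s)^{-1}$ is holomorphic except for a simple pole at $0$, and it grows at most polynomially.
\end{cor}

\begin{proof}
By \eqref{e:K}, the operators $\cK_{s,m}$ are compact and $\cL_{\ii b}$ has essential spectral radius at most $\theta$. By \eqref{e:LY}, its spectral radius is at most $1$. Suppose $\cL_{\ii b}F=\omega F$ with $|\omega|=1$ and $F\ne0$. Then $|F|\le\cL_0^n|F|\to\EE|F|$, so $|F|$ is constant. It follows that $e^{-\ii br(ay)}F(ay)=\omega F(y)$ for all $a$ and $y$. Thus $\cL_{\ii kb}F^k=\omega^kF^k$ for all $k$, which contradicts Theorem~\ref{t:dolg} if $b\ne0$. Since $\|\cL_0^nF-\EE F\|\le\theta^n\|F\|$, the second assertion follows from analytic perturbation theory. The third follows from the first two and Theorem~\ref{t:dolg}.
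\end{proof}

\section{Decay of correlations and the proof of Theorem A}\label{s:A}

We pass from Corollary~\ref{c:res} to correlations by the Laplace transform, as in \cite{Po,Do}.

\begin{proof}[Proof of Theorem~\ref{A}]
Uniqueness and full support are in Theorem~\ref{t:unique}. For $x\in\cB^\Z$, let $\pi(x)$ be the projection to $T^1M$ of the vector on the orbit of $v(x)$ whose foot point satisfies $u_{\xi(x)}=0$. Then $f_{r(x)}\pi(x)=\pi(\sigma x)$. We have only moved the cross-section along the flow by a bounded time, so $\mu$ is the normalized image of $\bp^\Z\times dt$ on $\{0\le t<r(x)\}$ under $(x,t)\mapsto f_t\pi(x)$. Suppose $x$ and $x'$ agree on $[-m,m]$. By \eqref{e:close} and Lemmas~\ref{l:jac}(1) and~\ref{l:sand},
\begin{equation}\label{e:pi}
|r(x)-r(x')|+d(f_t\pi(x),f_t\pi(x'))\le C\theta^m\qquad(0\le t\le r(x)).
\end{equation}

Assume $\|\psi_i\|_{C^\alpha}\le1$ and $\int\psi_1\,d\mu=0$. Put $\varrho(t)=\int\psi_1\cdot\psi_2\circ f_t\,d\mu$ for $t\ge0$, and $\varrho(t)=0$ for $t<0$. We work in a strip $|\re s|\le\ep$, with $\ep$ small in terms of $\alpha$. Define
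\[
F_s(x)=\int_0^{r(x)}e^{st}\psi_1(f_t\pi(x))\,dt,\qquad G_s(x)=\int_0^{r(x)}e^{-st}\psi_2(f_t\pi(x))\,dt.
\]
For $\re s>0$, splitting the orbit at its returns shows that the Laplace transform of $\varrho$ satisfies
\[
(\EE r)\,\widehat\varrho(s)=E(s)+\sum_{n\ge1}\EE\big[F_s\,e^{-sr_n}\,G_s\circ\sigma^n\big].
\]
Here $E(s)$ accounts for pairs of times before the first return. It is bounded and holomorphic in the strip.

Replace the letters outside $[-m,m]$ by $a_*$, and take successive differences in $m$. By \eqref{e:pi} this gives $F_s=\sum_{m\ge0}F_{s,m}$, where $F_{s,m}$ is holomorphic in $s$, depends only on $x_{-m},\dots,x_m$, and satisfies $|F_{s,m}|\le C\theta^{\alpha m}e^{2\ep T(x_0)}$. Decompose $G_s=\sum_kG_{s,k}$ in the same way. The term
\[
I_{m,k,n}=\EE\big[F_{s,m}\,e^{-sr_n}\,G_{s,k}\circ\sigma^n\big]
\]
has modulus at most $C\theta^{\alpha(m+k)}e^{C'\ep n}$, with $C'$ independent of $\ep$. So the terms with $n\le m+k$ add up to a bounded holomorphic function. For $n>m+k$, independence gives
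\[
I_{m,k,n}=\int_\Omega G^*_{s,k}\,\cL_s^{\,n-m-k-1}F^*_{s,m}\,d\PP,
\]
where
\[
F^*_{s,m}(y)=\EE\big[F_{s,m}e^{-sr_{m+1}}\mid(x_{m+1},x_{m+2},\dots)=y\big],\qquad G^*_{s,k}=e^{-sr_k}\,G_{s,k}\circ\sigma^k.
\]
By \eqref{e:roof}, $\|F^*_{s,m}\|\le C(1+|s|)\theta^{\alpha m}e^{C'\ep m}$ and $\|G^*_{s,k}\|_{L^1}\le C\theta^{\alpha k}e^{C'\ep k}$. These terms therefore add up to
\[
\int_\Omega\Big(\sum_kG^*_{s,k}\Big)\,(1-\cL_s)^{-1}\Big(\sum_mF^*_{s,m}\Big)\,d\PP.
\]
By Corollary~\ref{c:res}, $\widehat\varrho$ extends to the strip with at most a simple pole at $0$. Since $\mu$ is ergodic, the residue $\lim_{s\downarrow0}s\widehat\varrho(s)$ is zero. Thus $\widehat\varrho$ is holomorphic and $|\widehat\varrho(s)|\le C(1+|s|)^C$, uniformly in $\psi_1$ and $\psi_2$.

Let $\chi$ be a smooth probability density supported in $[0,1]$, and put $\chi_\delta(t)=\delta^{-1}\chi(t/\delta)$ for $0<\delta\le1$. In the strip, its Laplace transform is $O(\delta^{-k}(1+|s|)^{-k})$ for every $k$. Fix $k$ large, apply the inversion formula to $\varrho*\chi_\delta$, and move the contour to $\re s=-\ep/2$. This gives $|\varrho*\chi_\delta(t)|\le C\delta^{-k}e^{-\ep t/2}$. For $t\ge1$ we also have $|\varrho(t)-\varrho*\chi_\delta(t)|\le C\delta^\alpha$. Taking $\delta=e^{-\ep t/(4k)}$ completes the proof.
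\end{proof}

\section{Closed geodesics and the proof of Theorem B}\label{s:B}

In this section $\vp=-h$, so that $\Phi=-h\tau$. This potential has the pressure gap, because $h_{\rm top}(\Sing)<h$ \cite{LWW,CKP2}.

\begin{lem}\label{l:count}
Up to an error $O(e^{(h-c)t})$, the number in Theorem~\ref{B} equals the number of primitive periodic orbits in $\cA^\Z$ of $\tau$-length at most $t$.
\end{lem}

\begin{proof}
The orbits that avoid $\cU$ form a compact invariant set $\Lambda$. Its entropy is less than $h$, by Theorem~\ref{t:unique} and upper semicontinuity. Distinct regular primitive closed orbits are not freely homotopic, by Proposition~\ref{p:geo}(3). So, for small fixed $\delta$, those with length in $[t,t+\delta]$ give a $(t,\delta)$-separated set. The regular closed orbits in $\Lambda$ are therefore negligible.

Let $x\in\cA^\Z$ be the periodic repetition of $g\in G$. If $v(x)\in R$, then $\xi(x)=g\xi(x)\in gV^+$, so $v(x)$ has itinerary $x$. The primitive periodic orbits of this kind correspond bijectively to the closed orbits meeting $R$, and these are regular.

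If $v(x)\notin R$, then no $v(\sigma^ix)$ lies in $R$. The orbit does not meet $\Gamma R$ at intermediate times either. Indeed, $R$ is open in $T^1X|_\cD$, and $v(x)$ is a limit of vectors of $R$ whose first returns spell $g$. So the orbit lies in $\Lambda$. The separation argument in Lemma~\ref{l:tail} now shows that there are only $O(e^{(h-c)t})$ such $g$ with $T(g)\le t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Consider the zeta function
\[
\log\zeta(h+s)=\sum_{n\ge1}\frac1n\sum_{x\in\cA^\Z,\ \sigma^nx=x}e^{-(h+s)\tau_n(x)},
\]
which converges for $\re s>0$ by \eqref{e:all}. Expand $e^{-h\tau_n(x)}=\prod_{0\le i<n}\sum_m\phi_m(\sigma^ix)$ as a sum over $n$-periodic markings. The markings that cover every gap contribute a bounded holomorphic function on $\re s>-\ep$. This follows from \eqref{e:rare} when $T(x_{0,n})>Kn$, and from Lemma~\ref{l:marks}(2) and \eqref{e:all} otherwise. A marking with $k\ge1$ uncovered gaps per period is a cyclic sequence of $k$ clusters. Moving the origin to one of these gaps replaces the factor $1/n$ by $1/k$. Since $r$ and $\tau$ have the same periodic sums on $\cB^\Z$, these markings contribute
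\[
\sum_{k\ge1}\frac{Z_k(s)}k,\qquad Z_k(s)=\sum_{v\in\cB^k}\PP[v]\,e^{-sr_k(vvv\cdots)}.
\]

We estimate $Z_k$ by Ruelle's telescoping argument \cite{Ru}. For $0\le m\le k$ put $Z_{k,m}=\sum_{w\in\cB^m}\cL_s^k1_{[w]}(wy_*)$. For $|\re s|\le\ep$, the bounds \eqref{e:roof} and \eqref{e:K} give $|Z_{k,0}|\le\|\cL_s^k\|$ and
\[
|Z_k-Z_{k,m}|\le|s|\theta^me^{C\ep k},\qquad|Z_{k,m}-Z_{k,m-1}|\le C(1+|s|)\theta^me^{C\ep m}\|\cL_s^{k-m}\|.
\]
Sum over $m\le k$. By Theorem~\ref{t:dolg}, $|Z_k(s)|\le C|s|^Ce^{-ck}$ when $|\im s|\ge b_0$. By Corollary~\ref{c:res}, $Z_k$ also decays exponentially near each point $\ii b\ne0$.

Near $s=0$, let $e_s$ and $\ell_s$ be right and left eigenvectors for $\omega(s)$, with $\ell_s(e_s)=1$. Take $m=\lfloor k/2\rfloor$. Using \eqref{e:K} twice,
\[
Z_{k,m}=\omega(s)^{k-m}\ell_s(\cK_{s,m}e_s)+O(e^{-ck})=\omega(s)^k+O(e^{-ck}),
\]
and the same then holds for $Z_k$. So $(1-\omega(s))\zeta(h+s)$ is holomorphic and nonzero near $0$.

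We conclude, after decreasing $\ep$ and using Cauchy's estimate, that $-\zeta'/\zeta(h+s)-1/s$ is holomorphic and of polynomial growth on $\re s>-\ep$. The rest is the classical argument, as in \cite{PS}. The function $-\zeta'/\zeta$ is the Laplace transform of the positive measure $\sum_{\gamma}\sum_{j\ge1}|\gamma|\,\delta_{j|\gamma|}$, where $\gamma$ ranges over the primitive periodic orbits and $|\gamma|$ is the $\tau$-length. Bound $1_{[0,t]}$ from above and below by cutoffs smoothed at scale $\delta$, and move the contour as in Section~\ref{s:A}. This gives
\[
\sum_{j|\gamma|\le t}|\gamma|=\frac{e^{ht}}h+O\big(\delta e^{ht}+\delta^{-C}e^{(h-\ep/2)t}\big).
\]
Take $\delta=e^{-ct}$ with $c$ small. The terms with $j\ge2$ contribute $O(te^{ht/2})$. Partial summation and Lemma~\ref{l:count} give the theorem.
\end{proof}

\section{The proof of Theorem C and examples}\label{s:C}

\begin{proof}[Proof of Theorem~\ref{C}]
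Assume $P(\vp)=0$. With the notation \eqref{e:inf}, define for small $(z,s)\in\mathbb C^2$
\[
\Phi_m^{z,s}=[\vp]_m+(1+z)[\psi]_m+[-\psi]_m+(1-s)[1]_m+[-1]_m.
\]
For real $z$ and $s$, this is an approximation of $\vp+z\psi-s$. Let $\phi_m^{z,s}$ and $\bq^{z,s}$ be the associated weights, and put $\ep=|z|+|s|$. Each of the five sequences is increasing. So the increments $d_m^{z,s}=\Phi_m^{z,s}-\Phi_{m-1}^{z,s}$ satisfy $|d_m^{z,s}|\le(1+\ep)d_m^{0,0}$, and $d_m^{0,0}\le CT(x_0)$. Also $|\Phi_m^{z,s}-\Phi_m^{0,0}|\le C\ep T(x_0)$. From the inequality $e^{(1+\ep)d}-1\le(1+\ep)e^{\ep d}(e^d-1)$, valid for $d\geq0$, we obtain
\[
|\phi_m^{z,s}(x)|\le e^{C\ep T(x_0)}\phi_m^{0,0}(x).
\]
By the exponential moment in Theorem~\ref{t:unique}, the total weight $Q(z,s)=\sum_\omega\bq^{z,s}(\omega)$ of all clusters is holomorphic near $(0,0)$.

The pressure gap is a $C^0$-open condition. So Theorem~\ref{t:unique} gives $Q(z,P(\vp+z\psi))=1$ for small real $z$. Let $\nu,\widehat\nu,\nu'$ be as in the proof of Proposition~\ref{p:walk}, for $(z,s)=(0,0)$. Cauchy's estimate gives $|\partial_s\log\phi_m|\le CT(x_0)$ at this point. By Kac's formula, $\partial_sQ(0,0)=\int\partial_s\log\bq\,d\nu'$ is a positive multiple of
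\[
\int\partial_s\log\phi_{m_0}\,d\widehat\nu=\int e^{-\Phi}\,\partial_s\sum_m\phi_m\,d\nu=-\int\tau\,d\nu\ne0.
\]
The implicit function theorem shows that $z\mapsto P(\vp+z\psi)$ is analytic near $0$.

If $M$ is a surface, then $P(\Sing,q\vp^u)\le0<P(q\vp^u)$ for all $q<1$, by \cite[Lemma 9.1]{CKP1}. The remaining assertions follow from the first one and Theorem~\ref{A}.
\end{proof}

We end with examples in arbitrary dimension.

\begin{cor}
Theorem~\ref{A} and the first assertion of Theorem~\ref{C} apply to every $\vp\in\cH$ with
\[
\sup_{\Sing}\vp-\inf_{T^1M}\vp<h-h_{\rm top}(\Sing).
\]
In particular, they apply to constants and to $q\vp^u$ for all $q$ near $0$.
\end{cor}

\begin{proof}
We have $P(\Sing,\vp)\le h_{\rm top}(\Sing)+\sup_{\Sing}\vp$ and $P(\vp)\ge h+\inf\vp$, so the inequality implies the pressure gap. Its right side is positive by \cite{LWW,CKP2}.
\end{proof}

\end{document}
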